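\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\H{\mathbb{H}}
\def\W{\mathbb{W}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cV{\mathcal{V}}
\def\e{\varepsilon}
\def\p{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[Optimal regularity of minimal graphs in Heisenberg groups]
{Optimal regularity of minimal graphs\\ in Heisenberg groups $\H^n$, $n>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{minimal surfaces, Heisenberg group, characteristic points, optimal regularity}

\begin{abstract}
We prove that area minimizing $t$-graphs of bounded variation in $\H^n$, $n>1$, are of class $C^{1,1}$, also across their characteristic set, and that they need not be $C^2$. Every perimeter minimizer with Euclidean Lipschitz boundary has the same regularity. In $\H^2$ and $\H^3$ the second derivatives of entire minimizing graphs obey a universal bound.
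\end{abstract}
\maketitle

\section{Introduction}

We realize the Heisenberg group $\H^n$ as the set of pairs $(z,t)$ with $z=(x,y)\in\R^n\times\R^n$ and $t\in\R$. Writing $z^*=\frac12(-y,x)$, the product is $(z,t)(\tilde z,\tilde t)=(z+\tilde z,t+\tilde t-\langle z^*,\tilde z\rangle)$. The horizontal layer has the orthonormal basis
\[
X_i=\p_{x_i}+\tfrac12y_i\p_t,\qquad Y_i=\p_{y_i}-\tfrac12x_i\p_t,\qquad i=1,\dots,n,
\]
and $T=\p_t$ spans the center. If $u$ has bounded variation, the horizontal area of the $t$-graph $\{t=u(z)\}$ over an open set $A\subset\R^{2n}$ is the total variation
\[
\mathcal A(u,A)=|Du+z^*dz|(A).
\]
We call $u\in BV_{loc}(\Omega)$ a \emph{minimizer} if $\mathcal A(u,A)\le\mathcal A(v,A)$ whenever $u-v$ has compact support in $A\Subset\Omega$. The Euler--Lagrange equation is
\begin{equation}\label{eq}
\dv\frac{F}{|F|}=0,\qquad F=\nabla u+z^*.
\end{equation}
It is degenerate at every point, in the direction of $F$. It has no classical meaning on the \emph{characteristic set} $\{F=0\}$, where the graph is tangent to the horizontal distribution.

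The existence theory is well developed, see \cite{GN,Pa,CHY,SV,PSTV}. Cheng, Hwang and Yang \cite{CHY} solved the Dirichlet problem in the Lipschitz class by Riemannian approximation. Serra Cassano and Vittone \cite{SV} proved that $BV$ minimizers are locally bounded. Pinamonti, Serra Cassano, Treu and Vittone \cite{PSTV} obtained Lipschitz regularity under the bounded slope condition. The last two results are sharp in $\H^1$, and further examples of low regularity are in \cite{Ri}.

For $n>1$ the picture is different. Capogna, Citti and Manfredini \cite{CCM} proved the smoothness of intrinsic graphs which are limits of Riemannian minimal graphs with uniform Euclidean Lipschitz bounds. They deduced that the minimizers of \cite{CHY} are smooth near points where the approximations satisfy a uniform non-degeneracy condition. Their analysis does not reach the characteristic set. For general perimeter minimizers, height estimates and approximation theorems at flat points were obtained in \cite{MV,Mo,MS}.

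Here we determine the exact interior regularity of minimizing graphs, with no assumption on the solution or on how it was constructed. All function spaces are the Euclidean ones, and $B_r$ is the ball of $\R^{2n}$ centered at the origin.

\begin{theorem}\label{main}
Let $n>1$ and let $u\in BV_{loc}(\Omega)$ be a minimizer. Then $u\in C^{1,1}_{loc}(\Omega)$, and $u$ is $C^\infty$ outside its characteristic set. If $\Omega=B_2$ and $\|u\|_{L^1(B_2)}\le M$, then $\|u\|_{C^{1,1}(B_1)}\le C(n,M)$.
\end{theorem}

This cannot be improved, even for polynomial boundary data.

\begin{theorem}\label{sharp}
For every $n>1$, the minimizer in $B_1$ with boundary values $x_1y_1$ is not of class $C^2$ in any neighborhood of the origin.
\end{theorem}

The method also applies to the parametric problem. It gives the following counterpart of the classical theorem on Lipschitz minimal hypersurfaces, with characteristic points allowed.

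\begin{theorem}\label{lip}
Let $n>1$ and let $E$ minimize the horizontal perimeter in an open subset of $\H^n$. Assume that $E$ is locally the subgraph, in some direction, of a Euclidean Lipschitz function. Then $\p E$ is a $C^{1,1}$ hypersurface, and it is $C^\infty$ near its non-characteristic points.
\end{theorem}

Besides planes and hyperbolic paraboloids, there are other entire minimizing graphs for every $n>1$, as Giovannardi and Verzellesi have recently shown \cite{GV}. In low dimensions a Bernstein type statement nevertheless survives.

\begin{corollary}\label{entire}
If $n=2$ or $n=3$, every minimizer on the whole of $\R^{2n}$ satisfies $|D^2u|\le C(n)$ almost everywhere. In particular it grows at most quadratically.
\end{corollary}

The main difficulty is that no monotonicity formula is available at characteristic points, so that we cannot reduce the problem to cones in $\H^n$. We compare instead two quantities attached to a smooth point of the graph. One is the scale $\rho$ on which the surface is a controlled intrinsic graph. The other is $\alpha=1/|F|$, the positive Jacobi field generated by vertical translations. The product $\alpha\rho$ is invariant under dilations, and we will see that
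\[
|D^2u|\le C\big(1+(\alpha\rho)^{-2}\big).
\]
Thus we need a lower bound for $\alpha\rho$. The proof has two steps.

\smallskip
{\bf STEP 1.} A minimizer which is close to a vertical hyperplane is smooth, with estimates. Hence $\rho$ is positive almost everywhere and continuous under convergence of minimizers. This step is a tool. It combines De Giorgi's iteration with improvement of flatness in the style of Savin \cite{Sa}. The limit operator is the one found by Monti \cite{Mo}.

\smallskip
{\bf STEP 2.} Where $\alpha\rho$ is small, the graph resembles a vertical cylinder over a non-flat Euclidean area minimizing hypersurface. On such a cylinder every positive Jacobi field decays faster than $1/\rho$ along some sequence. This ultimately comes from Simons' eigenvalue estimate, in the singular version due to Zhu \cite{Zh}. We can therefore move to a nearby point where $\rho$ has doubled and $\alpha\rho$ has not increased. Repeating this we reach the unit scale, where a strong maximum principle bounds $\alpha$ from below. The comparison of curvature with a positive Jacobi field is in the spirit of Ecker and Huisken \cite{EH}. The decay of Jacobi fields on singular Euclidean cones was exploited by Simon \cite{Si} and Wang \cite{Wa}.

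\section{Notation and known facts}

From now on $n>1$. The constants $c,C>0$ depend only on $n$, unless otherwise stated.

\subsection{Perimeter minimizers}

We write $\nabla_H$ and $\dv_H$ for the horizontal gradient and divergence, and $\delta_r(z,t)=(rz,r^2t)$. The distance $d$ is the one induced by the gauge $(|z|^4+16t^2)^{1/4}$, and $B(p,r)$ are its balls. By an \emph{isometry} we mean a composition of left translations and unitary rotations of $z$.

A set $E$ has locally finite perimeter in an open set $\cO\subset\H^n$ if $\nabla_H\chi_E=-\nu\mu$ there, with $\mu$ a Radon measure and $|\nu|=1$. It is a \emph{minimizer} in $\cO$ if no compactly supported modification decreases its perimeter. We use the following facts, see \cite{MV} for (H1) and (H2).

\begin{itemize}
\item[(H1)] If $p\in\spt\mu$ and $B(p,2r)\subset\cO$, both $E$ and its complement have measure at least $cr^{2n+2}$ in $B(p,r)$. We always take the open representative of $E$ with $\p E=\spt\mu$. Its exterior is a minimizer too.
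\item[(H2)] Every sequence of minimizers has a subsequence which converges in $L^1_{loc}$ to a minimizer. The boundaries converge locally in the Hausdorff sense.
\item[(H3)] At $\mu$-almost every point, the blow-ups of $E$ converge to a vertical half-space \cite{FSSC}.
\item[(H4)] If $u$ is a minimizer in $\Omega$, then $\{t<u(z)\}$ is a minimizer in $\Omega\times\R$ \cite{SV}.
\end{itemize}

\begin{lemma}\label{calib}
Let $E$ be a minimizer in $\cO$. Let $g\ge0$ be Lipschitz, with $\spt g\cap\overline E$ compact in $\cO$, and let $N$ be a smooth horizontal unit field near this set. Then
\[
\int g\,d\mu\le\int_E|\nabla_Hg|,\qquad
\frac12\int g\,|\nu-N|^2d\mu\le\int_E\big(|\nabla_Hg|-\langle\nabla_Hg,N\rangle-g\dv_HN\big).
\]
\end{lemma}

\begin{proof}
For small $\delta>0$ the superlevel sets of $(1-\delta g)\chi_E$ are competitors for $E$. On an open set $A\Subset\cO$ containing $\spt g\cap\overline E$, the coarea formula gives $\mu(A)\le\int_A(1-\delta g)\,d\mu+\delta\int_E|\nabla_Hg|$. This is the first inequality. For the second, subtract the identity $\int g\langle\nu,N\rangle d\mu=\int_E\dv_H(gN)$.
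\end{proof}

\subsection{Intrinsic graphs}

Let $\W=\{x_1=0\}$ and $z'=(x_2,\dots,x_n,y_2,\dots,y_n)$. Every point is uniquely a product $w\exp(sX_1)$ with $w\in\W$. Here
\[
s=x_1,\qquad w=(y_1,z',\tau),\qquad \tau=t-\tfrac12x_1y_1.
\]
In these coordinates $X_1=\p_s$ and $Y_1=\p_{y_1}-s\p_\tau$. The remaining fields keep their form, with $\tau$ in place of $t$. We put $D_r=\{|(y_1,z')|<r,\ |\tau|<r^2\}\subset\W$ and $\cC_r=\{|s|<r,\ w\in D_r\}$.

For a smooth function $\phi(w)$ set $\nabla^\phi=(\p_{y_1}-\phi\p_\tau,X_2,\dots,X_n,Y_2,\dots,Y_n)$ and
\[
L\phi=\sum_{i=1}^{2n-1}\nabla^\phi_i\Bigg(\frac{\nabla^\phi_i\phi}{\sqrt{1+|\nabla^\phi\phi|^2}}\Bigg).
\]
This is the mean curvature operator of \cite{CCM}. If $f=s-\phi(w)$ and $N=\nabla_Hf/|\nabla_Hf|$, then $\dv_HN=-L\phi$ on $\{f=0\}$.

Minimizers satisfy the following \emph{touching principle}:
\begin{equation}\label{touch}
\text{if $E\subset\{s\le\phi\}$ near $(\phi(w_0),w_0)\in\p E$, then $L\phi(w_0)\ge0$.}
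\end{equation}
Indeed, adding $|w-w_0|^4$ to $\phi$ we may assume that the contact is strict. If $L\phi(w_0)<0$, Lemma \ref{calib} with $g=(f+\delta)_+$ near the contact point gives $0\le-\int_Eg\dv_HN<0$ for small $\delta$. The symmetric statement holds for the exterior of $E$.

The linearization of $L$ at $\phi$ has the form
\[
L'_\phi=\sum a_{ij}\nabla_i^\phi\nabla_j^\phi+\sum b_i\nabla_i^\phi+b_0,\qquad (a_{ij})>0.
\]
In particular $L'_0=\Delta_\W=\p_{y_1}^2+\sum_{i\ge2}(X_i^2+Y_i^2)$. Since $[X_2,Y_2]=-\p_\tau$, the fields $\nabla^\phi_i$ satisfy H\"ormander's condition uniformly. Harnack's inequality and the interior estimates \cite{Ho,Bo,NSW,Je,CDG} give
\begin{equation}\label{harnack}
\|\omega\|_{C^m(D_{1/2})}\le C\inf_{D_{1/2}}\omega\qquad\text{if $\omega\ge0$ and $L'_\phi\omega=0$ in $D_{3/4}$,}
\end{equation}
where $C$ depends on $m$ and on bounds for finitely many derivatives of $\phi$.

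\subsection{Euclidean minimizers}

If a vertical cylinder $G\times\R$ is a minimizer in $\H^n$, then $G$ minimizes the Euclidean perimeter in $\R^{2n}$. To see this, insert a competitor for $G$ in a long slab $|t|<h$. The two ends cost an amount independent of $h$.

Let $G\subset\R^{2n}$ be a nontrivial entire Euclidean minimizer. Denote by $\Sigma$ the regular part of $\p G$ and by $A$ its second fundamental form.

\begin{itemize}
\item[(E1)] $\Sigma$ is connected \cite{BG}. If $G$ is not a half-space, then $2n\ge8$, and the blow-downs of $G$ subconverge to minimizing cones which are not half-spaces \cite{Gi}.
\item[(E2)] Two such sets, one contained in the other, coincide if their boundaries meet \cite{Si}.
\item[(E3)] Let $G$ be a cone and not a half-space. Then the link $\Sigma\cap\p B_1$ contains a smooth relatively compact domain $U$ whose first Dirichlet eigenfunction $\varphi>0$ satisfies $\Delta\varphi+|A|^2\varphi=\lambda\varphi$ with $\lambda>2n-3$. Indeed, the supremum of these eigenvalues is at least $2n-2$ by \cite[Theorem 1.1]{Zh}.
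\end{itemize}

\section{From flatness to $C^\infty$}

We say that $E$ is \emph{$\e$-close to $\phi$ in $\cC_r$} if $\{s<\phi-\e\}\subset E\subset\{s<\phi+\e\}$ in $\cC_r$.

\subsection{Linearization}

\begin{lemma}\label{sob}
Let $U(\sigma,w)$ be integrable and supported in $[-2,2]\times\overline{D_1}$. Let $b(\sigma,w)$ be smooth with $|b|+|\p_\tau b|\le1$. Denote by $\cV(U)$ the sum of the total variations of
\[
\p_\sigma U,\qquad(\p_{y_1}-b\p_\tau)U,\qquad X_iU,\ Y_iU\quad(i\ge2).
\]
Then $\|U\|_{L^\varkappa}\le C\cV(U)$ for some $\varkappa=\varkappa(n)>1$. A bound on $\cV(U)$ gives precompactness in $L^1$, uniformly in $b$.
\end{lemma}

\begin{proof}
Integration in $\sigma$ gives $\|U\|_1\le C\cV$. The flows of $X_2$ and $Y_2$ preserve measure, and their commutator is a translation in $\tau$. Hence a translation by $\ell$ in $\tau$ changes $U$ by at most $4|\ell|^{1/2}\cV$ in $L^1$. The mollification $U_\ell$ in the variable $\tau$, at scale $\ell\le1$, therefore satisfies
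\[
\|U-U_\ell\|_1\le C\ell^{1/2}\cV,\qquad\|\p_\tau U_\ell\|_1\le C\ell^{-1/2}\cV.
\]
Every other coordinate derivative is one of the listed fields plus $\tilde b\,\p_\tau$, with $\tilde b$ and $\p_\tau\tilde b$ bounded. By Friedrichs' lemma, $\|(\tilde b\,\p_\tau U)_\ell-\tilde b\,\p_\tau U_\ell\|_1\le C\|U\|_1$. Thus $\|\nabla U_\ell\|_1\le C\ell^{-1/2}\cV$. Choosing $\ell=|h|$ we find $\|U(\cdot+h)-U\|_1\le C|h|^{1/2}\cV$ for every Euclidean translation $h$. So $U$ is bounded in $W^{1/4,1}$, and both claims follow.
\end{proof}

\begin{proposition}\label{linear}
Let $\phi_j\to0$ in $C^\infty(\overline{D_1})$, $\e_j\to0$ and $\sup|L\phi_j|=o(\e_j)$. Let $E_j$ be minimizers which are $\e_j$-close to $\phi_j$ in $\cC_1$. Then there is $v$, with $|v|\le1$ and $\Delta_\W v=0$ in $D_1$, such that along a subsequence $E_j$ is $o(\e_j)$-close to $\phi_j+\e_jv$ in $\cC_r$, for every $r<1$.
\end{proposition}

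\begin{proof}
We take $j$ large and omit it when possible. Put $f=s-\phi$, $\sigma=f/\e$ and $N=\nabla_Hf/|\nabla_Hf|$. We have $1\le|\nabla_Hf|\le2$ and $|N-X_1|\le1/4$. Moreover $|\dv_HN|\le C\e$ where $|\sigma|\le2$.

\emph{Energy estimate.} Fix $k\in[-2,1]$ and $\zeta\in C_c^\infty(D_r)$ with $0\le\zeta\le1$. Set $g=\zeta^2(\sigma-k)_+$ and $\Lambda=1+\|\nabla\zeta\|_\infty^2$. Let $I(k,r)$ be the measure of $E\cap\{\sigma>k,\ w\in D_r\}$ with respect to $d\sigma\,dw$. Where $g>0$ we have $\nabla_Hg=\lambda N+\xi$, with $\lambda=\zeta^2|\nabla_Hf|/\e$ and $\xi=2\zeta(\sigma-k)\nabla_H\zeta$. On $E$ this gives
\[
|\nabla_Hg|-\langle\nabla_Hg,N\rangle\le\frac{|\xi|^2}{2\lambda}\le C\e\Lambda.
\]
Since $ds=\e\,d\sigma$, Lemma \ref{calib} yields
\begin{equation}\label{cacc}
\int g\,d\mu\le C\Lambda I(k,r),\qquad\int g\,|\nu-N|^2d\mu\le C\e^2\Lambda I(k,r).
\end{equation}

For $Z\in\{Y_1,X_2,\dots,Y_n\}$ the field $\tilde Z=Z-(Zf)X_1$ is orthogonal to $N$. In the coordinates $(\sigma,w)$, the fields $\e X_1$ and $\tilde Z$ are those of Lemma \ref{sob}, with $b=\phi+\e\sigma$. With respect to $d\sigma\,dw$,
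\[
\p_\sigma\chi_E=-\langle X_1,\nu\rangle\mu,\qquad|\tilde Z\chi_E|\le C\e^{-1}|\nu-N|\mu.
\]
By \eqref{cacc} and the Cauchy--Schwarz inequality,
\begin{equation}\label{var}
\cV(g\chi_E)\le C\Lambda I(k,r).
\end{equation}
Lemma \ref{sob} now gives $(k'-k)I(k',r')^{1/\varkappa}\le C(r-r')^{-2}I(k,r)$ for $k'>k$ and $r'<r$. By De Giorgi's iteration, for every $\delta>0$ there is $\eta=\eta(n,\delta)>0$ such that
\begin{equation}\label{dg}
I(k,1)\le\eta\quad\Longrightarrow\quad\sigma\le k+\delta\ \text{ on }E\cap\{w\in D_{1/2}\}.
\end{equation}
The symmetric statement holds for the exterior of $E$.

\emph{The limit.} By \eqref{var} with $k=-2$, a subsequence of $E_j$ converges in $L^1_{loc}(d\sigma\,dw)$. The positive part of $\p_\sigma\chi_E$ is at most $C|\nu-N|^2\mu$, and so it tends to zero locally. Hence the limit is a subgraph $\{\sigma<v(w)\}$ with $|v|\le1$.

Let $v^*(w)$ and $v_*(w)$ be the largest and the smallest cluster value of $\sigma_j$, over all sequences $(\sigma_j,w_j)\in\p E_j$ with $w_j\to w$. Clearly $v_*\le v^*$. Fix $w_0\in D_1$ and a small $r$. The sets $\delta_{1/r}(w_0^{-1}E_j)$ satisfy the hypotheses of the proposition with $\e_j/r$ in place of $\e_j$, and the variable $\sigma$ is unchanged. So \eqref{dg} gives
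\begin{equation}\label{leb}
\int_{w_0D_r}(v-k)_+\le\frac\eta2r^{2n+1}\quad\Longrightarrow\quad v^*(w_0)\le k+\delta.
\end{equation}
There is a symmetric statement for $v_*$. It follows that $v^*=v=v_*$ at the Lebesgue points of $v$, hence almost everywhere.

Suppose that a smooth $\psi$ touches $v^*$ strictly from above at $w_0$. Along a subsequence, $\phi_j+\e_j(\psi+c_j)$ touches $E_j$ from above at points $w_j\to w_0$, with $c_j\to0$. By \eqref{touch},
\[
0\le L\big(\phi_j+\e_j(\psi+c_j)\big)(w_j)=\e_j\Delta_\W\psi(w_0)+o(\e_j).
\]
Thus $\Delta_\W v^*\ge0$ in the viscosity sense, and therefore in the sense of distributions \cite{Is}. Likewise $\Delta_\W v_*\le0$. So $v$ is a distributional solution, and we may take it to be smooth. Now \eqref{leb} shows that $v^*=v=v_*$ everywhere, which is the claim.
\end{proof}

\subsection{Polynomial approximation}

\begin{proposition}\label{flat}
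For every $m\ge1$ there are $\e_m,C_m>0$ with the following property. If a minimizer $E$ is $\e$-close to $0$ in $\cC_1$ and $\e\le\e_m$, then $E=\{s<\phi\}$ in $\cC_{1/2}$, with $\|\phi\|_{C^m(D_{1/2})}\le C_m\e$.
\end{proposition}

\begin{proof}
Let $k=2m$. In this proof the constants depend on $k$. Give $\tau$ weight two and the other variables of $\W$ weight one. Let $\mathcal P$ be the space of polynomials of weighted degree at most $k$ that vanish at $0$. Let $\mathcal M\subset\mathcal P$ consist of those $P$ for which the Taylor polynomial of $LP$ at $0$, of weighted degree $k-2$, is zero. This set is invariant under the rescaling $P\mapsto r^{-1}P\circ\delta_r$.

The operator $\Delta_\W$ maps $\mathcal P$ onto the polynomials of weighted degree at most $k-2$, as one sees by solving recursively in powers of $y_1$. Hence, near $0$, the set $\mathcal M$ is a smooth manifold, tangent at $0$ to the kernel of $\Delta_\W$. Since $LP-\Delta_\W P$ vanishes to second order at $P=0$,
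\begin{equation}\label{rem}
|LP|\le C\|P\|^2r^{k-1}\quad\text{in }D_r,\qquad P\in\mathcal M,\ \|P\|\le1,\ r\le1.
\end{equation}

\emph{Claim.} There are $\theta,\eta\in(0,1/2)$ and $C$ such that the following holds. Suppose that $0\in\p E$ and that $E$ is $\e$-close to $P\in\mathcal M$ in $\cC_1$, where $\e\le\eta$, $\|P\|\le\eta$ and $\sup_{D_1}|LP|\le\eta\e$. Then $E$ is $\e\theta^{k+1/2}$-close in $\cC_\theta$ to some $P'\in\mathcal M$ with $\|P'-P\|\le C\e$.

Consider a sequence $E_j,P_j,\e_j$ of such data with $\eta_j\to0$. Proposition \ref{linear} provides $v$, and $v(0)=0$. The Taylor polynomial $Q\in\mathcal P$ of $v$ satisfies $\Delta_\W Q=0$, $\|Q\|\le C_0$ and $|v-Q|\le C_0\theta^{k+1}$ in $D_\theta$, with $C_0$ universal. As $\mathcal M$ is a manifold and $P_j\to0$, there are $P_j'\in\mathcal M$ with $(P_j'-P_j)/\e_j\to Q$. If $C_0\theta^{1/2}\le1/2$, these polynomials have the required properties for large $j$, with $C=2C_0$. This proves the claim by contradiction.

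Assume first that $0\in\p E$, and iterate the claim starting from $P_0=0$. We obtain $P_i\in\mathcal M$ such that $E$ is $\e\theta^{i(k+1/2)}$-close to $P_i$ in $\cC_{\theta^i}$. The coefficients of weight $l$ of $P_{i+1}-P_i$ are at most $C\e\theta^{i(k+1/2-l)}$, so $\|P_i\|\le C\e$. After rescaling by $r=\theta^i$, the closeness is $\e r^{k-1/2}$, while by \eqref{rem} the mean curvature is at most $C\e^2r^k$. The hypotheses of the claim thus persist if $\e$ is small. The limit $P$ of the $P_i$ satisfies $\|P\|\le C\e$, and $E$ is $C\e r^{k+1/2}$-close to $P$ in $\cC_r$ for all $r\le1$.

We apply this, at a fixed small scale, to $p^{-1}E$ for each $p=(s_p,w_p)\in\p E\cap\cC_{1/2}$. If $q=(s_q,w_q)$, then $p^{-1}q$ has coordinates $(s_q-s_p,\Theta_p(w_q))$. Here $\Theta_p$ is affine, has bounded coefficients and vanishes at $w_p$. Put $\|w\|=\inf\{r:w\in D_r\}$. For $q\in\p E\cap\cC_{1/2}$ we get
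\[
|s_q-s_p-P_p(\Theta_p(w_q))|\le C\e\max\{|s_q-s_p|,\|\Theta_p(w_q)\|\}^{k+1/2},\qquad\|P_p\|\le C\e.
\]
For small $\e$ this forces the maximum to equal $\|\Theta_p(w_q)\|$, which is at most $C|w_q-w_p|^{1/2}$. Hence $\p E$ is the graph of a function $\phi$. At each point $\phi$ differs by at most $C\e|w-w_p|^{m+1/4}$ from a polynomial with coefficients bounded by $C\e$. Campanato's characterization of H\"older spaces concludes the proof.
\end{proof}

We call $p\in\p E$ \emph{regular} if $\p E$ is a smooth non-characteristic hypersurface near $p$.

\begin{corollary}\label{reg}
(a) If some blow-up of a minimizer $E$ at $p$ is a vertical half-space, then $p$ is regular. In particular $\mu$ is concentrated on the regular set, and every point near which $\p E$ is a non-characteristic $C^1$ hypersurface is regular.

(b) If minimizers $E_j$ converge to $E$, then $\p E_j\to\p E$ smoothly near each regular point of $E$.
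\end{corollary}

\begin{proof}
(a) By (H2) and Proposition \ref{flat}, $\p E$ is a non-characteristic $C^1$ hypersurface near $p$. Its blow-ups at all nearby points are then vertical half-spaces, so the proposition applies there for every $m$. The statement on $\mu$ follows from (H3).

(b) Given $m$, choose a scale on which $E$, after an isometry and a dilation, is $\e_m/2$-close to $0$. Then apply Proposition \ref{flat} to $E_j$.
\end{proof}

\subsection{The regularity scale}

\begin{definition}
Let $E$ be a minimizer in $\cO$ and let $p\in\p E$. A number $r>0$ is \emph{admissible} at $p$ if, after an isometry taking $p$ to $0$ and the dilation $\delta_{1/r}$, we have $\cC_1\subset\cO$ and $E=\{s<\phi\}$ in $\cC_1$, where $\phi$ is smooth and
\[
\phi(0)=0,\qquad\nabla^\phi\phi(0)=0,\qquad|\p_\tau\phi|+|D^2\phi|\le1/4\quad\text{in }D_1.
\]
We denote by $\rho(p)$ the supremum of the admissible numbers, and set $\rho(p)=0$ if there are none.
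\end{definition}

Replacing $r$ by $\lambda r$, with $\lambda<1$, improves the bound $1/4$ to $\lambda/4$. Thus $\rho(p)>0$ exactly at the regular points, and $\rho(p)=\infty$ only if $E$ is a vertical half-space.

\begin{lemma}\label{scale}
(a) The function $\phi$ in the definition satisfies $\|\phi\|_{C^m(D_{3/4})}\le C(n,m)$ for every $m$.

(b) Let $E_j\to E$ and $p_j\in\p E_j$, $p_j\to p$. If $\liminf\rho_j(p_j)>0$, then $p$ is regular. If the domains of the $E_j$ exhaust $\H^n$, then $\rho_j(p_j)\to\rho(p)$ in $[0,\infty]$.
\end{lemma}

\begin{proof}
A sequence of functions $\phi$ as in the definition subconverges in $C^1$, and the limit graph bounds a minimizer. By Corollary \ref{reg} the limit is smooth and the convergence is locally smooth. This proves (a), the first part of (b), and $\limsup\rho_j(p_j)\le\rho(p)$. Conversely, let $r$ be admissible at $p$ and let $\lambda<1$. By smooth convergence and the improved bound $\lambda/4$, the number $\lambda r$ is admissible at $p_j$ for large $j$.
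\end{proof}

\section{From $BV$ to $C^{1,1}$}

\subsection{Monotone minimizers}

Let $V$ be a right-invariant vector field. In the left-invariant frame, $V=V_H+\vartheta T$, where $V_H$ is horizontal with constant coefficients and $\vartheta$ is an affine function of $z$. We say that $E$ is \emph{$V$-monotone} if $V\chi_E\le0$. On the regular set, writing locally $E=\{\psi<0\}$, we define
\[
\alpha=\frac{T\psi}{|\nabla_H\psi|},\qquad\beta=\frac{V\psi}{|\nabla_H\psi|}=\langle V_H,\nu\rangle+\vartheta\alpha.
\]
Theorem \ref{main} needs only the case $V=T$, in which $\beta=\alpha$.

A function $a$ on the regular set is a \emph{Jacobi field} if $L'_\phi\big(a\sqrt{1+|\nabla^\phi\phi|^2}\big)=0$ in every representation of $\p E$ as an intrinsic graph. The flow of $V$ consists of left translations, which preserve the equation $L\phi=0$. So $\beta$ is a Jacobi field, and it is nonnegative if $E$ is $V$-monotone. By \eqref{harnack} and Lemma \ref{scale}(a), nonnegative Jacobi fields satisfy a uniform Harnack inequality, with derivative estimates, on the scale $\rho$.

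\begin{lemma}\label{hess}
Let $E$ be a $T$-monotone minimizer and let $p$ be a regular point with $\alpha(p)>0$. Near $p$, the set $E$ is the subgraph of a smooth function $u(z)$ with $|F|=1/\alpha$. At $p$,
\[
|D^2u|\le C\big(1+(\alpha\rho)^{-2}\big).
\]
\end{lemma}

\begin{proof}
The first assertion follows from the implicit function theorem, taking $\psi=t-u(z)$. Both $|D^2u|$ and $\alpha\rho$ are invariant under isometries and dilations. So we may assume that $p=0$, that $\rho(0)=2$ and that $E=\{s<\phi\}$ as in the definition of $\rho$.

The function $\omega=-\phi_\tau\ge0$ solves $L'_\phi\omega=0$, and $\omega(0)=\alpha$. Hence $|\nabla\phi_\tau(0)|\le C\alpha$ by \eqref{harnack}. Write $\xi=(y_1,z')$ and solve $s=\phi(\xi,\tau)$ for $\tau=h(s,\xi)$, so that $u=h+sy_1/2$. Since $\phi_\xi(0)=0$, at the origin we have
\[
h_{\xi\xi}=-\frac{\phi_{\xi\xi}}{\phi_\tau},\qquad h_{s\xi}=-\frac{\phi_{\tau\xi}}{\phi_\tau^2},\qquad h_{ss}=-\frac{\phi_{\tau\tau}}{\phi_\tau^3}.
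\]
These are bounded by $C(\alpha^{-1}+\alpha^{-2})$.
\end{proof}

\subsection{Vertical cylinders}

The next lemma is Bony's propagation of maxima. No regularity of $\p E$ is assumed.

\begin{lemma}\label{smp}
Let $S$ be a connected smooth non-characteristic hypersurface with zero mean curvature. Let $E$ be a minimizer in a neighborhood of $S$, lying on one side of $S$. If $\p E$ meets $S$, then it contains $S$.
\end{lemma}

\begin{proof}
The contact set is closed in $S$, and we show that it is open. Locally $S=\{s=\phi\}$ and $E\subset\{s<\phi\}$. Let $\Gamma\subset\W$ be the projection of the contact set. Let $w_0\in\Gamma$, and let $h$ be a smooth function with $h(w_0)=0$ and $h\le0$ on $\Gamma$. We claim that $\nabla^\phi h(w_0)=0$.

If not, put $g=e^{\lambda h}-1-|w-w_0|^4$. For $\lambda$ large and a small ball $B$ centered at $w_0$, we have $L'_\phi g\ge1$ and $|b_0|\max_B|g|\le1/2$ in $B$. Moreover $g<0$ on $\Gamma\cap\p B$. So for small $\delta>0$ the function $s-\phi+\delta g$ is negative on the part of $\overline E$ over $\p B$. Its maximum $c_\delta$ on the part of $\overline E$ over $\overline B$ is therefore attained over the interior of $B$, and $0\le c_\delta\le\delta\max_Bg$. Thus $\phi-\delta g+c_\delta$ touches $E$ from above. On the other hand
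\[
L(\phi-\delta g+c_\delta)=-\delta L'_\phi g+c_\delta b_0+O(\delta^2)<0,
\]
which contradicts \eqref{touch}.

By the claim, the fields $\nabla^\phi_i$ are orthogonal to all exterior normals of $\Gamma$. Bony's theorem \cite{Bo} shows that their flows preserve $\Gamma$. By Chow's theorem $\Gamma$ is open.
\end{proof}

\begin{lemma}\label{vert}
Let $E$ be a $T$-monotone minimizer in $\Omega\times\R$, and suppose that $\alpha(p)=0$ at a regular point $p$. Then $\p E$ contains the vertical line through $p$. If $\Omega=\R^{2n}$, then $E$ is a vertical cylinder.
\end{lemma}

\begin{proof}
By \eqref{harnack}, $\alpha$ vanishes near $p$. So in a neighborhood $B\times(t_1,t_2)$ of $p$ we have $E=B^-\times(t_1,t_2)$, where $B^-$ is one side of a connected smooth minimal hypersurface $\Sigma_0\subset B$. By monotonicity, $E\subset B^-\times\R$ in $B\times(t_1,\infty)$, and $E\supset B^-\times\R$ in $B\times(-\infty,t_2)$. We apply Lemma \ref{smp} to $E$ in the first region and to its exterior in the second. This gives $\Sigma_0\times\R\subset\p E$.

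Let $\Omega=\R^{2n}$. The vertical translates of $E$ converge monotonically, in the two directions, to minimizing cylinders with $G_1\times\R\subset E\subset G_2\times\R$. By (H2), both $\p G_1$ and $\p G_2$ contain $\Sigma_0$. Hence $G_1=G_2$ by (E2).
\end{proof}

On a cylinder $G\times\R$ the regular set is $\Sigma\times\R$, and $\rho$ does not depend on $t$. For functions independent of $t$, the Jacobi equation is the Euclidean one, with operator $\mathcal J=\Delta_\Sigma+|A|^2$. The Jacobi field in the next lemma is allowed to depend on $t$.

\begin{lemma}\label{decay}
Let $G\times\R$ be a nontrivial minimizer in $\H^n$ which is not a half-space. Let $a$ be a positive Jacobi field on $\Sigma\times\R$. Then $a\rho<1$ at some point where $\rho>2$.
\end{lemma}

\begin{proof}
Suppose that $a\rho\ge1$ on $\{\rho>2\}$. We may assume $0\in\p G$. Put $N=2n-1$, so that $N\ge7$ by (E1), and set $\kappa=1+\frac1{2N}$ and $\gamma=1+\frac1N$.

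\emph{Reduction to a Euclidean supersolution.} Let $\underline a(z)=\inf_ta(z,t)$. By \eqref{harnack}, $\log a$ changes at a rate at most $C/\rho$ along horizontal curves in $\Sigma\times\R$. Since $\Sigma$ is connected, $\underline a$ is positive and
\begin{equation}\label{loglip}
|\nabla_\Sigma\log\underline a|\le C/\rho.
\end{equation}
Moreover $\mathcal J\underline a\le0$ in the viscosity sense. Indeed, let $\psi(z)$ touch $\underline a$ from below at $z_0$. By \eqref{harnack}, suitable vertical translates of $a$ converge near $(z_0,0)$ to a Jacobi field which $\psi$ touches from below at that point. Hence $\mathcal J\psi(z_0)\le0$.

\emph{Choice of scales.} Let $z_j$ maximize $\rho$ on $\p G\cap\overline{B_{2^j}}$. By (E1) and Lemma \ref{scale}(b), the ratios $2^{-j}\rho(z_j)$ stay in a compact subset of $(0,\infty)$. Our assumption then gives $\underline a(z_j)\ge c'2^{-j}$ for large $j$, with $c'>0$, so that $2^{\kappa j}\underline a(z_j)\to\infty$. Consequently there are infinitely many $j$ such that
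\begin{equation}\label{peak}
\underline a(z_{j+i})\ge2^{-\kappa i}\underline a(z_j)\qquad\text{for all }i\ge0.
\end{equation}
Along a subsequence of these indices, $2^{-j}G$ converges to a minimizing cone which is not a half-space. The convergence is smooth on the regular part $\Sigma_\infty$ of the cone. By \eqref{loglip} and the connectedness of $\Sigma_\infty$, the functions $\underline a(2^j\,\cdot)/\underline a(z_j)$ subconverge locally uniformly to a positive function $a_\infty$ on $\Sigma_\infty$. This function satisfies \eqref{loglip}, and $\mathcal Ja_\infty\le0$ in the viscosity sense.

We may also assume that $2^{-j}z_{j+i}\to z^i$ for every $i$. The points $2^{-i}z^i$ lie in a fixed compact subset of $\Sigma_\infty$, and $a_\infty(z^i)\ge2^{-\kappa i}$ by \eqref{peak}. Let $U,\varphi,\lambda$ be given by (E3). The estimate \eqref{loglip} is scale invariant and $\Sigma_\infty$ is connected. Therefore, for some $c''>0$,
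\begin{equation}\label{lower}
a_\infty(r\theta)\ge c''r^{-\kappa}\qquad\text{for }r\ge1,\ \theta\in\overline U.
\end{equation}

\emph{A barrier.} We have $\mathcal J(r^{-l}\varphi)=\Pi(l)r^{-l-2}\varphi$, where $\Pi(l)=\lambda-l(N-2-l)$. Now
\[
\gamma(N-2-\gamma)<N-2<\lambda,\qquad2(N-4)\ge N-1.
\]
Hence $\Pi(\gamma)>0$ and $\Pi(\gamma)>\Pi(2)$. So the function $\psi=(r^{-\gamma}-r^{-2})\varphi$ is positive and satisfies $\mathcal J\psi>0$ in $\{r>1,\ \theta\in U\}$. It vanishes on the boundary of this set. By \eqref{lower}, $\psi/a_\infty\to0$ as $r\to\infty$, because $\gamma>\kappa$. Thus $\psi/a_\infty$ has a positive interior maximum. There a positive multiple of $\psi$ touches $a_\infty$ from below, which contradicts $\mathcal Ja_\infty\le0$.
\end{proof}

\subsection{Doubling the regularity scale}

\begin{proposition}\label{double}
There is $K=K(n)$ with the following property. Let $E$ be a $V$-monotone minimizer in $\cO$. Let $p$ be a regular point with $\rho(p)<\infty$, $\beta(p)>0$ and
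\[
B(p,K\rho(p))\subset\cO,\qquad K\rho(p)\big(|V_H|+\beta(p)\big)\le\vartheta(p).
\]
Then $n\ge4$, and there is a regular point $q\in B(p,K\rho(p))$ such that
\[
\rho(q)\ge2\rho(p),\qquad\beta(q)\rho(q)\le\beta(p)\rho(p).
\]
\end{proposition}

\begin{proof}
The statement is invariant under left translations, dilations and multiplication of $V$ by a positive constant. If it fails for $K=j\to\infty$, we may therefore take counterexamples $E_j,V_j$ with $p_j=0$, $\rho_j(0)=1$ and $\vartheta_j(0)=1$. Then the domains exhaust $\H^n$, $V_j\to T$ and $\beta_j(0)\to0$.

A subsequence converges to an entire $T$-monotone minimizer $E$. By Lemma \ref{scale} and Corollary \ref{reg}, $\rho(0)=1$ and $\alpha(0)=0$. By Lemma \ref{vert}, $E=G\times\R$. It is not a half-space, since $\rho(0)<\infty$. So $n\ge4$ by (E1).

The regular set $\Sigma\times\R$ is connected, and $\p E_j$ converges smoothly along it. By \eqref{harnack}, the functions $\beta_j/\beta_j(0)$ subconverge to a positive Jacobi field $a$ on $\Sigma\times\R$. Lemma \ref{decay} gives a point $q$ with $\rho(q)>2$ and $a(q)\rho(q)<1$. Take $q_j\in\p E_j$ with $q_j\to q$. By Lemma \ref{scale}(b), for large $j$ we have $q_j\in B(0,j)$, $\rho_j(q_j)>2$ and $\beta_j(q_j)\rho_j(q_j)<\beta_j(0)$. This is a contradiction.
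\end{proof}

\begin{corollary}\label{chain}
Let $E$ be a $V$-monotone minimizer in $\cO$ and let $p_0$ be a regular point. Let $r_0,c_0>0$ be such that $B(p_0,2Kr_0)\subset\cO$ and $4Kr_0|V_H|\le1$. Assume that in this ball $\vartheta\ge1/2$, that $\beta>0$ at the regular points, and that $\beta\ge c_0$ where $\rho\ge r_0$. Then
\[
\beta(p_0)\rho(p_0)\ge\min\{1/(4K),\,c_0r_0\}.
\]
\end{corollary}

\begin{proof}
Suppose that $\beta(p_0)\rho(p_0)<1/(4K)$. As long as $\rho(p_i)<r_0$, we apply Proposition \ref{double} at $p_i$ and obtain a point $p_{i+1}$. Its hypotheses hold at each step, because $\beta\rho$ does not increase and
\[
d(p_0,p_i)+K\rho(p_i)\le K\sum_{l\le i}\rho(p_l)<2Kr_0.
\]
After finitely many steps we reach $p_i\in B(p_0,2Kr_0)$ with $\rho(p_i)\ge r_0$. Then $\beta(p_0)\rho(p_0)\ge\beta(p_i)\rho(p_i)\ge c_0r_0$.
\end{proof}

\subsection{Proofs of the regularity theorems}

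\begin{proof}[Proof of Theorem \ref{main}]
After a left translation and a dilation we may assume that $\Omega=B_2$ and $\|u\|_{L^1(B_2)}\le M$. The constants may now depend on $M$. By (H4), the subgraph $E$ is a $T$-monotone minimizer in $\cO=B_2\times\R$, and clearly $\rho\le2$. If $(z,t)\in\p E$ with $z\in B_{3/2}$, then (H1) shows that $|u|\ge|t|-1$ on a set of measure at least $c$. Hence $|t|\le C$, and $|u|\le C$ in $B_{3/2}$. By Lemma \ref{vert}, $\alpha>0$ at all regular points over $B_{3/2}$.

Let $r_0=1/(8K)$. We claim that $\alpha\ge c_0(n,M)>0$ at the points over $B_{5/4}$ where $\rho\ge r_0$. Otherwise (H2), Lemma \ref{scale}(b) and Corollary \ref{reg} produce a $T$-monotone minimizer with a regular point over $\overline{B_{5/4}}$ at which $\alpha=0$. Its boundary over $B_{3/2}$ lies in $\{|t|\le C\}$, and this contradicts Lemma \ref{vert}. Corollary \ref{chain} now gives
\begin{equation}\label{key}
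\alpha\rho\ge c\qquad\text{at every regular point over }B_1.
\end{equation}

Let $\Omega_0\subset B_1$ be the projection of the set of these regular points. By monotonicity and Lemma \ref{hess}, $\Omega_0$ is open, $u$ is smooth in $\Omega_0$, and there
\begin{equation}\label{bounds}
0<|F|\le C\rho,\qquad|DF|\le C.
\end{equation}
Integrating $\nabla_H\chi_E=-\nu\mu$ in $t$, we see that $Du+z^*dz$ is the projection of $-\nu\mu$. By Corollary \ref{reg}(a), its restriction to $B_1$ is concentrated on $\Omega_0$. Thus $Du+z^*dz=F\,dz$, where we set $F=0$ on $B_1\setminus\Omega_0$. In particular $u$ is Lipschitz and $\p E$ is its graph.

If points of $\Omega_0$ converge to a point of $B_1\setminus\Omega_0$, then $\rho\to0$ along them by Lemma \ref{scale}(b). So $F$ is continuous, by \eqref{bounds}. It vanishes outside $\Omega_0$ and has bounded derivative in $\Omega_0$. Hence it is Lipschitz in $B_1$, with constant $C$. Finally, the characteristic set is exactly $B_1\setminus\Omega_0$.
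\end{proof}

\begin{proof}[Proof of Corollary \ref{entire}]
The subgraph is not a vertical half-space, so $\rho<\infty$. As $n\le3$, the hypotheses of Proposition \ref{double} with $V=T$ cannot hold at any point. Thus $\alpha\rho>1/K$ on the regular set. By Lemma \ref{hess}, $|DF|\le C(n)$ on $\{F\ne0\}$, and $DF=0$ almost everywhere on $\{F=0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}]
By Corollary \ref{reg}(a), it suffices to show that $\p E$ is $C^{1,1}$ near each point which is not regular. We translate such a point to $0$. By Lemma \ref{scale}(b), $\rho(p)\to0$ as $p\to0$. In this proof the constants depend on $E$.

Let $\mathbf n$ be the Euclidean outer normal, and let $\mathbf n_H$ be the vector of its scalar products with the fields $X_i,Y_i$. There is an open cone of vectors $v$ such that $\langle v,\mathbf n\rangle$ has a positive lower bound almost everywhere near $0$. Choose one whose $t$-component is nonzero. Using, if necessary, the automorphism $(x,y,t)\mapsto(x,-y,-t)$, we may assume that this component is $1$. Let $V$ be the right-invariant field with $V(0)=v$.

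In a neighborhood $\cO$ of $0$ we have $\vartheta\ge1/2$ and $\langle V,\mathbf n\rangle\ge c$. So $E$ is $V$-monotone, and $\beta=\langle V,\mathbf n\rangle/|\mathbf n_H|\ge c_0>0$ on the regular set. Corollary \ref{chain}, with $r_0$ small, gives $\beta\rho\ge c$ near $0$. Since $\beta=\langle V_H,\nu\rangle+\vartheta\alpha$ and $\rho\to0$, we obtain $\alpha\rho\ge c$ at the regular points near $0$.

In particular $\mathbf n_H\to0$ along the regular set as $p\to0$. The measure $\mu$ is $|\mathbf n_H|$ times the Euclidean surface measure, and it is concentrated on the regular set. So $\mathbf n_H=0$ at almost every other point of $\p E$. As $\langle V,\mathbf n\rangle\ge c$, it follows that $\mathbf n$ is almost everywhere close to $T$ near $0$. Hence $E$ is, near $0$, the subgraph of a Lipschitz function $u(z)$. It is $T$-monotone there and satisfies \eqref{key}. The part of the proof of Theorem \ref{main} which follows \eqref{key} is local, and it shows that $u\in C^{1,1}$.
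\end{proof}

\section{From $C^{1,1}$ to $C^2$: a counterexample}

In this section we write $x=x_1$ and $y=y_1$, and we denote by $F^x,F^y$ the corresponding components of $F$. Where $u$ is $C^2$ and $F\ne0$,
\begin{equation}\label{nondiv}
|F|^3\dv\frac F{|F|}=|F|^2\Delta u-D^2u(F,F).
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp}]
The datum $xy$ satisfies the bounded slope condition on $\p B_1$. By \cite{PSTV}, the Dirichlet problem has a unique minimizer $u$, which is Lipschitz and attains the datum. The area is invariant under unitary rotations of $z$, and under complex conjugation of $z$ combined with a change of sign of $u$. By uniqueness, $u$ depends on $z'$ only through $|z'|$, and it is odd in $x$ and in $y$.

\emph{A lower bound.} In $Q=B_1\cap\{x>0,\ y>0\}$ consider $v=xy/(2-x)$, whose graph in $\H^1$ is a ruled minimal surface. The field $F_v=\nabla v+z^*$ has
\[
F_v^y=\frac{x(4-x)}{2(2-x)}>0,\qquad F_v^x=\frac y{2-x}F_v^y.
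\]
Also $v_{yy}=0$, $v_{xy}=2/(2-x)^2$ and $v_{xx}=4y/(2-x)^3$. For $v$, the right hand side of \eqref{nondiv} is therefore
\[
v_{xx}\big((F_v^y)^2+|z'|^2/4\big)-2v_{xy}F_v^xF_v^y=\frac{y|z'|^2}{(2-x)^3}.
\]
So $N=F_v/|F_v|$ has positive divergence almost everywhere in $Q$.

On $\p Q$ we have $v\le u$. Hence $h=(v-u-\delta)_+$ has compact support in $Q$, for every $\delta>0$. Comparing $u$ with $u+h$, we find
\[
\int_{\{h>0\}}|F_v|\ge\int_{\{h>0\}}|F|\ge\int_{\{h>0\}}\langle F_v-\nabla h,N\rangle=\int_{\{h>0\}}|F_v|+\int h\dv N.
\]
Thus $h=0$, and
\begin{equation}\label{sub}
u\ge\frac{xy}{2-x}\ge\frac{xy}2+\frac{x^2y}4\qquad\text{in }Q.
\end{equation}

\emph{The contradiction.} Suppose that $u$ is $C^2$ near $0$. Since $u$ vanishes on $\{x=0\}$ and on $\{y=0\}$, the only second derivative that can be nonzero at the origin is $\lambda=u_{xy}(0)$. By \eqref{sub}, $\lambda\ge1/2$. We now work in the plane $z'=0$, where $F=(F^x,F^y)$ by symmetry. From \eqref{eq} and \eqref{nondiv},
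\begin{equation}\label{limit}
\frac{F^xF^y}{|F|^2}\to0\qquad\text{as }(x,y)\to0\text{ with }F\ne0.
\end{equation}
We have $F^x=(\lambda-\frac12)y+o(|z|)$ and $F^y=(\lambda+\frac12)x+o(|z|)$. Taking $x=y$ in \eqref{limit} we get $\lambda=1/2$.

Put $b(y)=F^x(0,y)=u_x(0,y)-y/2$, so that $b(y)=o(y)$. As $u$ is odd in $x$, for each fixed small $y$ we have
\[
u(x,y)=\frac{xy}2+b(y)x+o(x^2)\qquad\text{as }x\to0.
\]
Comparison with \eqref{sub} shows that $b(y)>0$ for small $y>0$.

Near the origin, $\p_xF^x=u_{xx}=o(1)$ and $\p_xF^y=u_{xy}+\frac12=1+o(1)$. Moreover $F^y(0,y)=0$. At the point $(b(y),y)$, both $F^x$ and $F^y$ are therefore equal to $b(y)(1+o(1))$ as $y\downarrow0$. Along these points $F^xF^y/|F|^2\to1/2$, which contradicts \eqref{limit}.
\end{proof}

\end{document}
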